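\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}

\begin{document}
\title{The law of motion of singularities along singular curves of rank two distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the differential equations obeyed by singularities of subelliptic waves along singular curves, for every complete sub-Riemannian structure of rank $2$ and step at most $3$, and in particular for every metric on a Martinet or Engel distribution. The wave-front set of any solution is a union of the corresponding rays. Conversely, any closed conic union of rays is the wave-front set of a solution, for all times if the structure is analytic, and on time intervals of an explicit length if it is only smooth. Singularities move at constant speed in the flat case. In general they accelerate, turn back, and can be trapped.
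\end{abstract}

\section{Introduction}
\subsection{Subelliptic waves and singular curves}

For a wave equation with elliptic Laplacian, the wave-front sets of solutions are the closed conic unions of null-bicharacteristics \cite{DH}. For a sub-Laplacian, Melrose \cite{Mel} and Letrouit \cite{Let} proved that the only other possible paths are abnormal extremals, run at speed at most $1$. Colin de Verdi\`ere and Letrouit \cite{CL} showed that such paths do occur: for the flat Martinet metric, they computed the wave-front sets of special solutions, whose singularities move at constant speeds. They expected an extension to more general rank $2$ distributions in dimension $3$. We give this extension, and we also determine how the singularities of an \emph{arbitrary} solution move.

\smallskip

Let $M$ be a manifold of dimension $d\geq3$, with a smooth density, a rank $2$ distribution and a metric on this distribution. In a local orthonormal frame $X_1,X_2$, the sub-Laplacian is $\Delta=-X_1^*X_1-X_2^*X_2$. We assume throughout that the sub-Riemannian distance is complete, and that
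\[
X_1,\ X_2\ \text{ and their brackets of length at most $3$ span } TM .
\]
This covers the contact, Martinet, Engel and $(2,3,5)$ distributions. The operator $\Delta$ is essentially self-adjoint \cite{Str}. A \emph{solution} is a solution of
\begin{equation}\label{e:wave}
i\partial_tu-\sqrt{-\Delta}\,u=0,\qquad u(0)\in(1-\Delta)^kL^2(M)\ \text{ for some }k .
\end{equation}
Let $h_j(q,p)=p\cdot X_j(q)$ and $|h|=(h_1^2+h_2^2)^{1/2}$, and let $\tau$ be the symbol of $i\partial_t$. Since $\tau=|h|$ on $WF(u)$, we regard $WF(u)$ as a subset of $\R\times(T^*M\setminus0)$.

We write $\{f,g\}=H_fg$, $h_{12}=\{h_1,h_2\}$, $h_{j12}=\{h_j,h_{12}\}$, and
\[
\Sigma=\{h_1=h_2=0\}\setminus0,\qquad \Sigma_2=\Sigma\cap\{h_{12}=0\}.
\]
On the manifold $\Sigma_2$ we set
\[
b=\tfrac12\sqrt{h_{112}^2+h_{212}^2}>0,\qquad
Z=\frac{h_{112}H_{h_2}-h_{212}H_{h_1}}{2b},\qquad
\kappa=\tfrac13\,Z\log b .
\]
These objects do not depend on the frame. The vector field $Z$ is tangent to $\Sigma_2$ and complete. Its orbits are the abnormal lifts of the singular curves, parametrized by arc length.

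\subsection{Main result}

Let $F_k(\mu)$, $k\geq1$, be the square root of the $k$-th eigenvalue of $-d_x^2+(\mu+x^2)^2$ on $L^2(\R)$. For $m<1$, $m\neq-1$, let
\[
P(m)=\int\frac{d\theta}{\sqrt{\cos\theta-m}},\quad
Q(m)=\int\frac{\cos\theta\,d\theta}{\sqrt{\cos\theta-m}},\quad
S(m)=\int\cos\theta\sqrt{\cos\theta-m}\,d\theta,
\]
the integrals being over $\{|\theta|\leq\pi,\ \cos\theta>m\}$. The functions $S$ and $v=Q/P$ extend continuously to $(-\infty,1]$, with $v(\pm1)=\pm1$. The function $v$ has a single zero $m_*\approx-0.65$.

\begin{defi}
A \emph{ray} is a curve $\gamma:\R\to T^*M\setminus0$, identified with its graph, of one of the following kinds:
\begin{itemize}
\item a \emph{bicharacteristic}, that is, an integral curve of $H_{|h|}$ outside $\Sigma$;
\item a \emph{constant} curve in $\Sigma$;
\item a \emph{quantum ray}: a curve in $\Sigma_2$ such that, for some $k$ and some function $\mu(t)$,
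\begin{equation}\label{e:q}
\dot\gamma=F_k'(\mu)\,Z(\gamma),\qquad \dot\mu=-\kappa(\gamma)\,F_k(\mu);
\end{equation}
\item a \emph{classical ray}: a curve in $\Sigma_2$ such that, for some function $m(t)\leq1$,
\begin{equation}\label{e:c}
\dot\gamma=v(m)\,Z(\gamma),\qquad \dot m=-\kappa(\gamma)\,\bigl(1-m\,v(m)\bigr).
\end{equation}
\end{itemize}
\end{defi}

\begin{theo}\label{t:main}
\begin{enumerate}
\item For every solution $u$, the set $WF(u)$ is a union of rays.
\item Let $J$ be an open interval, and let $W$ be a closed conic subset of $J\times(T^*M\setminus0)$ which is a union of rays restricted to $J$. Assume that the distribution and the metric are real-analytic, or that $|J|\sup|\kappa|\leq1+m_*$. Then there is a solution $u$ with $u(0)\in L^2$ such that
\begin{equation}\label{e:real}
WF(u)\cap\{t\in J\}=W,\qquad WF(u(t))=\{\rho:(t,\rho)\in W\}\quad\text{for all }t\in J .
\end{equation}
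\end{enumerate}
\end{theo}

For analytic structures one can take $J=\R$, and the description of wave-front sets is complete. For smooth structures on long intervals we prove slightly less, and this requires some vocabulary.

The quantity $b^{1/3}F_k(\mu)$ is constant along \eqref{e:q}. The \emph{action} $I=S(m)/\sqrt b$ is constant along \eqref{e:c} as long as $m\neq-1$. At $m=-1$ the function $v$ is not Lipschitz and uniqueness fails: a classical ray may \emph{slide}, that is, keep $m=-1$ for some time while its action varies. A classical ray with constant action is called \emph{adiabatic}.

An \emph{excursion} is a compact arc of a classical ray on which $m=-1$ exactly at the two ends, with $\kappa\neq0$ at both. Its \emph{phase} is
\[
\Theta=\int\frac{2\sqrt b}{P(m)}\,dt .
\]
Moving the starting point along the orbit of $Z$ embeds the excursion in a family parametrized by $I$. The excursion is \emph{isochronous} if $\Theta$ is constant near it in this family.

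\begin{theo}\label{t:smooth}
For any smooth structure and any $J$, the conclusion \eqref{e:real} holds if the classical rays used to form $W$ are adiabatic. It holds without this restriction if there is no isochronous excursion of duration less than $|J|$.
\end{theo}

We do not know whether the last hypothesis can be removed for non-analytic structures.

\paragraph{Organization of the paper.} Section \ref{s:comm} contains examples and a discussion of earlier work. In Section \ref{s:model} we give a normal form, prove a positivity estimate for the quartic oscillator, and show that limits of rays are rays. Point 1 of Theorem \ref{t:main} is proved in Section \ref{s:nec}, and Theorem \ref{t:smooth} in Section \ref{s:suf}. In Section \ref{s:theta} we study $\Theta$ and deduce Point 2.

\section{Comments on the main result}\label{s:comm}
\subsection{Examples}

On $\R^3$, take $X_1=\partial_x$ and $X_2=\partial_y+x^2B(y)\partial_z$, with $B>0$ analytic. Then $\Sigma_2=\{x=\xi=\eta=0\}$, and on $\{\zeta>0\}$ we have $Z=\partial_y$ and $b=\zeta B(y)$.

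\begin{enumerate}
\item \emph{The flat case $B=1$.} Here $\kappa=0$. The set $\{(t;0,y(t),0;0,0,\zeta):t\in\R,\ \zeta>0\}$ is the wave-front set of a solution if and only if $y$ is affine with slope in $[-1,1]$. The bound of \cite{Mel,Let} allows every $1$-Lipschitz function. Moreover, for each closed $K\subset[-1,1]$, some solution has singular support $\{0\}\times tK\times\{0\}$ at each time $t$. In \cite[Theorem 1.2]{CL} this is obtained, with explicit data, for $K=F_1'(\operatorname{supp}\phi)$, where $F_1'$ is strictly monotonic on $\operatorname{supp}\phi$.

\item \emph{Trapping: $B=1+y^2$.} Since $\inf F_k>0$ and $b^{1/3}F_k(\mu)$ is conserved, a singularity carried by a quantum ray stays for all time in a bounded part of the singular curve.

\item \emph{Reflection: $B=e^{-3y}$.} Here $\kappa=-1$. Along a quantum ray $\mu$ runs through $\R$, so the speed $F_k'(\mu)$ changes sign. It never equals $-1$. On the other hand, a classical ray which reaches $m=m_*$ had speed $-1$ a finite time earlier, because $\dot m=3S/P$ and $P/S$ is integrable on $(-1,m_*)$. By Lemma \ref{l:limit}, these quantum rays carry singularities although they are not limits of bicharacteristics.
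\end{enumerate}

\subsection{Related works}

\paragraph{Propagation along singular curves.} The closest works are \cite{CL} and \cite{Mel,Let}. Savale \cite{Sav} studied the quasi-contact case, which has rank $3$. Semiclassical measures were studied by Benedetto \cite{Ben} on the Engel group, and by Arnaiz \cite{Arn} for eigenfunctions of the flat Martinet sub-Laplacian. The splitting into an operator-valued and a scalar regime, and the drift $v$, appear in \cite{Arn}. In both of these models $\kappa=0$.

\paragraph{The classical dynamics.} The reduction of Martinet geodesics to a pendulum is well known, see \cite{BT}. So is the adiabatic motion of ``snake orbits'' along the zero line of a magnetic field, see \cite{EMPW}. For averaging across a separatrix we refer to Neishtadt \cite{Nei}. That theory discards a set of initial conditions of small measure. Wave-front sets detect these exceptional orbits, and this is why rays can slide.

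\paragraph{Methods.} Section \ref{s:nec} is a two-scale version of Ivrii's energy method for symmetric systems \cite{Ivr}. The wave packets of Section \ref{s:suf} are modelled on those of Ralston \cite{Ral} and Hagedorn \cite{Hag}.

\section{Normal form and properties of the quartic oscillator}\label{s:model}
\subsection{The functions $F_k$ and $v$}\label{s:Fv}

We use the following facts, for which we refer to \cite[Sections 3 and 6]{CL}. The eigenvalues $F_k^2$ are simple, positive and analytic in $\mu$, and the eigenfunctions depend smoothly on $\mu$ in the Schwartz space. Moreover $|F_k'|<1$, $F_k\to\infty$ at $\pm\infty$, and $\mu/F_k(\mu)$ tends to $1$ at $+\infty$ and to $-\infty$ at $-\infty$.

An integration by parts gives $S=\frac12\int\sin^2\theta\,(\cos\theta-m)^{-1/2}d\theta>0$. Hence
\begin{equation}\label{e:PQS}
S'=-Q/2,\qquad 3S=P-mQ .
\end{equation}
These identities imply the conservation of $I$. For $m<-1$ and for $|m|<1$ we have, respectively,
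\[
Q=-\frac12\int_{-\pi}^{\pi}\frac{\sin^2\theta\,d\theta}{(\cos\theta-m)^{3/2}},\qquad
Q=\sqrt2\int_{-\pi/2}^{\pi/2}\frac{1-(1-m)\sin^2\phi}{\sqrt{1-\frac{1-m}2\sin^2\phi}}\,d\phi .
\]
Thus $Q$ is negative and decreasing on $(-\infty,-1)$, and increasing on $(-1,1)$, where it has one zero $m_*$. Near $-1$, both $P$ and $-Q$ are of size $|\log|m+1||$, and $P+Q$ is bounded. The function $v$ is analytic on $(-\infty,1]\setminus\{-1\}$, and $v=O(1/|m|)$ at $-\infty$. We set $v(-\infty)=0$.

\smallskip

Let $\tau,\beta>0$, $\eta\leq\tau$, $w=(X,\Xi)\in\R^2$ and $q=\eta+\beta X^2$. On the curve $\Xi^2+q^2=\tau^2$, consider the \emph{fast flow} generated by
\[
\mathcal F=(\Xi\,\partial_X-2\beta Xq\,\partial_\Xi)/\tau .
\]
Writing $(\Xi,q)=\tau(\sin\theta,\cos\theta)$ turns it into a pendulum. The curve is a point, a periodic orbit, a figure eight (for $\eta=-\tau$), or two periodic orbits exchanged by $w\mapsto-w$. In each case an even continuous function $f$ has the same mean $\langle f\rangle$ for all invariant probability measures. Therefore its time averages converge uniformly to $\langle f\rangle$. Using $\langle\mathcal F(X\Xi)\rangle=0$, we find
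\begin{equation}\label{e:means}
\langle q\rangle/\tau=v(\eta/\tau),\qquad 3\beta\langle X^2q\rangle/\tau=\tau-\eta\,v(\eta/\tau).
\end{equation}
For $\tau=\beta=1$ the curve encloses the area $2S(\eta)$.

\subsection{A normal form}

Let $\Gamma$ be a compact arc of an orbit of $Z$, of any length. Its projection to $M$ is immersed. We pull back the structure and the solutions by a local diffeomorphism from a tubular neighbourhood. We may thus assume that this projection is embedded in $\R^d$.

\begin{lemm}\label{l:nf}
After rotating $(h_1,h_2)$ by an angle which is homogeneous of degree $0$, there are homogeneous symplectic coordinates $(x,y,z;\xi,\eta,\zeta)$ near $\Gamma$, with $z\in\R^{d-2}$, such that
\[
h_1=\xi,\qquad h_2=\eta+x^2\beta+\xi c .
\]
Here $\beta>0$ has degree $1$. The function $c$ has degree $0$, is independent of $x$, and vanishes for $\xi=\eta=0$. On $\Sigma_2=\{x=\xi=\eta=0\}$ we have $\beta=b$ and $Z=\partial_y$. On $\Gamma$ we have $z=0$ and $\zeta=\zeta_0$.
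\end{lemm}

\textit{Proof.} Such a rotation changes $h_{12}$ by a combination of $h_1$ and $h_2$. On $\Sigma_2$ it therefore rotates $(h_{112},h_{212})$ and preserves $b$ and $Z$. We arrange that $h_{212}=0$ and $h_{112}=2b$ there, so that $Z=H_{h_2}$.

Put $\xi=h_1$, and define $x$ by $H_{h_1}x=1$, with $x=0$ on $\{h_{12}=0\}$. On the conic symplectic manifold $\{x=\xi=0\}$, the Hamiltonian field of $h_2$ equals $Z$ along $\Gamma$, and it is not radial. The homogeneous Darboux theorem, extended along the flow as in \cite[Proposition 26.1.6]{Hor}, gives coordinates $(y,z;\eta,\zeta)$ on this manifold with $h_2=\eta$. We extend them by the commuting flows of $H_x$ and $H_\xi$. Since $\partial_xh_2=h_{12}$ vanishes for $x=0$, Taylor's formula gives the form of $h_2$. On $\Sigma_2$ we have $2\beta=h_{112}$ and $c=H_{h_2}x=0$. \qed

\subsection{A positivity estimate}\label{s:pos}

Given scales $N\ll\lambda$, we put
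\begin{equation}\label{e:scales}
\sigma=\sqrt{N/\lambda},\qquad \hbar=\frac1{N\sigma},\qquad w=(X,\Xi)=(x/\sigma,\xi/N),
\end{equation}
and we rename $(\tau/N,\eta/N,\zeta/\lambda)$ as $(\tau,\eta,\zeta)$. We call $w$ the fast variable and $s=(t,y,z,\tau,\eta,\zeta)$ the slow variable. We consider two regimes: the \emph{quantum} regime $\hbar=1$, that is $N=\lambda^{1/3}$, and the \emph{classical} regime $\hbar\to0$.

In this subsection $\beta=\beta(y,z,\zeta)$ is the restriction of $\beta$ to $\Sigma_2$. We take $\tau\geq0$, and in the classical regime we exclude $\tau=\eta=0$. Define a set $\cC$, and a function $\mathbf v$ on it, as follows. In both regimes $\cC$ contains $\{\tau=0\}$, where $\mathbf v=0$. The rest of $\cC$ is:
\begin{itemize}
\item in the quantum regime, the union of the sheets $\tau=\beta^{1/3}F_k(\mu)$, where $\mu=\eta\beta^{-1/3}$, with $\mathbf v=F_k'(\mu)$;
\item in the classical regime, the set where $\tau>0$ and $m=\eta/\tau\leq1$, with $\mathbf v=v(m)$.
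\end{itemize}
The vector field
\[
\cY=\partial_t+\mathbf v\,\partial_y-\frac{\partial_y\beta}{3\beta}(\tau-\eta\mathbf v)\,\partial_\eta
\]
is continuous on $\cC$. Its integral curves project to constant rays if $\tau=0$, and otherwise to solutions of \eqref{e:q} or \eqref{e:c}.

For $j=1,2$, let $E_j$ be the symmetric matrix on $\mathbb C^3\ni(f_0,f_1,f_2)$ with quadratic form $2\operatorname{Re}f_0\bar f_j$. Given real functions $\varphi(s)$ and $g\in C_0^\infty(\R^2_w)$, we define, at a fixed $s$,
\begin{align*}
\ell_s(w)&=\tau-\Xi E_1-qE_2,\\
r_s(w)&=\partial_t\varphi+\partial_Xg\,E_1+(\partial_y\varphi-X^2\partial_y\beta\,\partial_\eta\varphi-2\beta X\partial_\Xi g)E_2 .
\end{align*}
A hat denotes the $\hbar$-Weyl quantization in $w$. Let $\omega=(1+\Xi^2+X^4)^{1/2}$. Let $\cH$ be the space with norm
\[
\|f\|_\cH^2=\|f\|^2+\|\hbar D_Xf_0\|^2+\|X^2f_0\|^2,
\]
and let $\cH^*$ be its dual. The component $f_0$ is thus measured in the Sobolev space of the order function $\omega$ \cite[Chapter 8]{Zwo}. Both $\hat\ell_s$ and $\hat r_s$ are bounded from $\cH$ to $\cH^*$.

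\begin{lemm}\label{l:pos}
Assume that $s\notin\cC$, or that $s\in\cC$ and $\cY\varphi(s)>0$. Then there are $g$ and $c_0,K>0$ such that
\begin{equation}\label{e:pos}
c_0\|f\|_\cH^2\leq\langle\hat r_sf,f\rangle+K\|\hat\ell_sf\|_{\cH^*}^2 ,
\end{equation}
for $\hbar=1$ in the quantum regime, and for all small $\hbar$ in the classical regime. In the classical regime, moreover, $r_s(w)$ is positive definite on $\ker\ell_s(w)$ for every $w$.
\end{lemm}

\textit{Proof. Quantum regime.} Take $g=0$ and let $H=D_X^2+q^2$. If $\tau=0$, the last two components of $\hat\ell_sf$ control the weighted norm of $f_0$, since $H>0$. Every term of $\langle\hat r_sf,f\rangle$ other than $\partial_t\varphi\|f\|^2$ contains $f_0$, and \eqref{e:pos} follows.

If $\tau>0$, the equation $\hat\ell_sf=k$ is equivalent to
\[
(\tau^2-H)f_0=\tau k_0+D_Xk_1+qk_2,\qquad \tau f_1=D_Xf_0+k_1,\qquad\tau f_2=qf_0+k_2 .
\]
So $\hat\ell_s:\cH\to\cH^*$ is Fredholm. Its kernel is trivial if $s\notin\cC$. Otherwise it is spanned by the unit vector
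\begin{equation}\label{e:ker}
f=(\tau\psi,\hat\Xi\psi,q\psi)/(\sqrt2\,\tau),\qquad H\psi=\tau^2\psi,\quad\|\psi\|=1 .
\end{equation}
By the Feynman--Hellmann formula, $\langle q\psi,\psi\rangle/\tau$ and $\partial_y\beta\langle X^2q\psi,\psi\rangle/\tau$ are the $\eta$ and $y$ derivatives of $\beta^{1/3}F_k(\eta\beta^{-1/3})$. Hence $\langle\hat r_sf,f\rangle=\cY\varphi>0$, and \eqref{e:pos} holds for $K$ large.

\smallskip

\textit{Classical regime.} We first choose $g$. If $s\notin\cC$, the kernels are trivial and we take $g=0$. If $s\in\cC$ and $\tau>0$, the kernel of $\ell_s(w)$ is nontrivial only for $\Xi^2+q^2=\tau^2$. It is then spanned by $(\tau,\Xi,q)/(\sqrt2\tau)$, on which the form $r_s$ takes the value
\[
G+\mathcal Fg,\qquad G=\partial_t\varphi+(\partial_y\varphi-X^2\partial_y\beta\,\partial_\eta\varphi)\,q/\tau .
\]
Near this curve take $g=\int_0^T(1-t'/T)\,G\circ e^{t'\mathcal F}dt'$. Then $G+\mathcal Fg$ is the average of $G$ over time $T$. For large $T$ it is uniformly close to $\langle G\rangle$, which equals $\cY\varphi$ by \eqref{e:means}.

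If $\tau=0$, the kernel lies in $\{f_0=0\}$, where the form is $\partial_t\varphi|f|^2$, except at the points $\Xi=q=0$. There are at most two such points, and $X\neq0$ at each. We choose $dg$ at these points so that $r_s=\partial_t\varphi\cdot\mathrm{Id}$.

Let now $\Lambda=\operatorname{diag}(\omega^{-1},1,1)$. The matrix symbol $\Lambda r_s\Lambda+K(\Lambda\ell_s\Lambda)^2$ is bounded with all its derivatives. We claim that it is uniformly positive for large $K$. On compact sets this follows from the positivity on the kernels. For large $|w|$ and $\tau>0$, the determinant $\tau(\tau^2-\Xi^2-q^2)/\omega^2$ of $\Lambda\ell_s\Lambda$ stays away from $0$. For large $|w|$ and $\tau=0$, we have $|\Lambda\ell_s\Lambda f|\geq|f_0|/C$, and the form $\Lambda r_s\Lambda$ is $\partial_t\varphi|f|^2$ on $\{f_0=0\}$. This proves the claim. For small $\hbar$, $\hat\Lambda$ is an isomorphism $L^2\to\cH$ and $\cH^*\to L^2$, with uniform bounds. G\aa rding's inequality gives \eqref{e:pos}. \qed

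To see the meaning of $r_s$, set, for a scalar symbol $a$,
\[
\bD a=\partial_ta+\{h_1,a\}E_1+\{h_2,a\}E_2,\qquad \ell=\tau-N^{-1}(h_1E_1+h_2E_2).
\]
By Lemma \ref{l:nf}, as $\sigma\to0$ we have, locally uniformly in $(s,w)$,
\begin{equation}\label{e:freeze}
\ell\to\ell_s,\qquad \bD(\varphi+\sigma g)\to r_s .
\end{equation}

\subsection{Limits of rays}

\begin{lemm}\label{l:limit}
Let $\gamma_n$ be rays, with $t_n\to t_0$ and $\gamma_n(t_n)\to\rho\in T^*M\setminus0$. Then a subsequence converges locally uniformly to a ray. If the $\gamma_n$ are bicharacteristics and $\rho\in\Sigma$, the limit is constant or classical.
\end{lemm}

\textit{Proof.} Constant rays need no argument.

\textit{Classical rays.} Here $\dot m_n$ is locally bounded. Along a subsequence, either $m_n$ converges, and we pass to the limit in \eqref{e:c}, or $m_n\to-\infty$, and the limit is constant.

\textit{Quantum rays.} Put $N_n=|\mu_n|+F_{k_n}(\mu_n)$, so that $|\dot N_n|\leq CN_n$ locally. If $N_n(t_n)$ is bounded, so is $k_n$, and we pass to the limit in \eqref{e:q}. Otherwise we may assume $N_n\to\infty$ locally uniformly. The function $m_n=\mu_n/F_{k_n}(\mu_n)$ satisfies \eqref{e:c} with $F'_{k_n}(\mu_n)$ in place of $v(m)$. We conclude as before, once we know that
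\[
N_n\to\infty,\quad m_n\to m\in[-\infty,1]\qquad\Longrightarrow\qquad F_{k_n}'(\mu_n)\to v(m).
\]
To prove this, rescale $x=N_n^{1/2}X$. This gives the operator $\hat\Xi^2+q^2$ with $\beta=1$, $\hbar=N_n^{-3/2}$ and $(\tau_n,\eta_n)=(F_{k_n}(\mu_n),\mu_n)/N_n$. Let $s$ be the limit point. Apply \eqref{e:pos}, in the classical regime, to $\varphi=\alpha t\pm y$ and to the vectors $f_n$ given by \eqref{e:ker}. We have $\hat\ell_sf_n\to0$ in $L^2$. Since $\ell_{s_n}$ is quadratic, the terms of $\hat r_s$ containing $g$ form a multiple of $[\hat\ell_{s_n},\hat g]$, and they do not contribute. Hence $\alpha\pm v(m)>0$ implies $\alpha\pm F'_{k_n}(\mu_n)>0$ for large $n$, as required.

\textit{Bicharacteristics.} The case $\rho\notin\Sigma$ is clear. If $\rho\in\Sigma$, any limit is a Lipschitz curve in $\Sigma$ tangent to $\operatorname{Span}(H_{h_1},H_{h_2})$. This plane meets $T\Sigma$ trivially where $h_{12}\neq0$, so the limit is constant if $\rho\notin\Sigma_2$.

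If $\rho\in\Sigma_2$, use Lemma \ref{l:nf} along a long arc. Before rescaling, $|h|$ is conserved and
\[
x^2+|\xi|+|\dot\eta|+|\dot z|+|\dot\zeta|\leq C(|h|+|\eta|).
\]
Use \eqref{e:scales} with $\lambda=1$ and $N=|h|+|\eta(t_n)|\to0$. On bounded time intervals $w$ stays bounded and $(\tau,\eta)$ stays away from $0$. The curves $s_n(t)$ are uniformly Lipschitz; let $s(t)\in\cC$ be a limit. Along $\gamma_n$ the derivative of a function $a$ is $\langle\bD a\,f,f\rangle$, where $f=(1,h_1/|h|,h_2/|h|)/\sqrt2\in\ker\ell$. If $\cY\varphi(s(t))>0$, then by Lemma \ref{l:pos} and \eqref{e:freeze}, $\varphi+\sigma g$ increases along $\gamma_n$ on a fixed neighbourhood of $t$. Thus $d\varphi(\dot s)\geq0$ whenever $d\varphi(\cY)>0$. Since $\dot t=1$, this gives $\dot s=\cY(s)$ almost everywhere. \qed

\section{Wave-front of an arbitrary solution}\label{s:nec}
\subsection{A second wave-front set}

The vector $U=(i\partial_tu,-iX_1u,-iX_2u)$ solves a first order system with principal symbol $\tau-h_1E_1-h_2E_2$. By the bracket condition, $WF(U)=WF(u)$. We quantize the rotation and the canonical transformation of Lemma \ref{l:nf} by operators on $M$ which are elliptic near $\Gamma$ \cite[Section 26.1]{Hor}. Keeping the name $U$, we get, microlocally near $\R\times\Gamma$,
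\[
LU\in C^\infty,\qquad L=i\partial_t-h_1^wE_1-h_2^wE_2-R,
\]
where $R$ has order $0$.

Fix sequences $\lambda\to\infty$ and $N=o(\lambda)$, in one of the two regimes. Then $N\geq\lambda^{1/3}$, and \emph{negligible} means $O(N^{-\infty})$. We write $\Op$ for the Weyl quantization of symbols in $(s,w)$. The Planck constants are $\hbar$ for $w$, and $1/N$ or $1/\lambda$ for $s$. The norms of $\cH$ and $\cH^*$ now include integration in $(t,y,z)$. The \emph{slow support} of a symbol is the closure of the projection of its support to the $s$ variables. We let $s$ vary in an open set $\mathcal O$, in which $(t,y,z,\zeta)$ lies in a bounded box of the chart and $(\tau,\eta)$ is arbitrary.

Let $U_\lambda$ be obtained from $U$ by a compactly supported cutoff at frequency $\lambda$, equal to $1$ near the points of $\{\tau=0\}\times\Sigma_2$ over this box. If $a$ has compact slow support in $\mathcal O$, then $\Op(a)$ localizes the unscaled $\tau$ and $\eta$ to size $o(\lambda)$. Now $WF(U)\cap\{\tau=\eta=0\}$ is contained in $\{x=\xi=0\}$. Hence $\Op(a)LU_\lambda$ is negligible, and $\Op(a)U_\lambda$ does not depend on the cutoff, up to negligible terms.

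In particular, we may cut off to an arbitrarily small neighbourhood of $x=\xi=0$. In the coefficients $\beta$, $c$ and $R$ we may then replace $(x,\xi/\lambda)$ by a smooth compactly supported function of it, equal to the identity near $0$ and bounded by a number $\delta_1$ as small as we like. We also truncate the symbols outside a large compact set of slow variables. Then $L=N\Op(\ell)-R$, and the symbol of $R$ is in $S(1)$.

\begin{defi}
The sequence $U_\lambda$ has \emph{order} $\nu$ at $s$ if $\|\Op(\chi)U_\lambda\|_\cH=O(N^{-\nu})$ for some $\chi\in C_0^\infty(\mathcal O)$ with $\chi(s)\neq0$. We denote by $\cW$ the complement in $\mathcal O$ of the largest open set on which $U_\lambda$ has every order.
\end{defi}

Some negative order holds everywhere. Since $\sqrt{-\Delta}\geq0$, we have $\cW\subset\{\tau\geq0\}$. By the independence of the cutoff,
\begin{equation}\label{e:proj}
(t,y,z,\tau,\eta,\zeta)\in\cW\quad\Longrightarrow\quad(t;0,y,z;0,0,\zeta)\in WF(U).
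\end{equation}
In the classical regime we remove $\{\tau=\eta=0\}$ from $\mathcal O$.

\subsection{Propagation of $\cW$}

Either of $\hbar$ and $\sigma$ may fail to be polynomially small in $N$. We rely only on the identity $\hbar\sigma=1/N$.

Let $\cT$ be the class of symbols $B_0+B_1E_1+B_2E_2$, where $B_0\in S(1)$ is a matrix and $B_1,B_2\in S(\omega)$ are scalar, with bounds uniform along the sequence. Call a scalar $a\in S(1)$ with compact slow support \emph{almost slow} if $\partial_wa\in\sigma S(1)$. For such $a$, and for $B\in\cT$, the Weyl calculus \cite[Chapter 4]{Zwo} gives three rules.
\begin{enumerate}
\item[(i)] $\Op(B)$ is bounded from $\cH$ to $\cH^*$. Up to $o(1)$, its norm is controlled by finitely many seminorms involving only $w$-derivatives.
\item[(ii)] $\Op(a)\Op(B)$ and $\Op(B)\Op(a)$ equal $\Op(aB)$ modulo $N^{-1}\Op(\cT)$.
\item[(iii)] $-i[N\Op(\ell),\Op(a)]=\Op(\bD a)$ modulo $N^{-1}\Op(\cT)$.
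\end{enumerate}
Indeed, the remainder in (ii) carries a factor $\hbar\sigma$, $1/N$ or $1/\lambda$. In (iii) the remainder is of third order. The symbol $\ell$ is quadratic in $w$, with coefficients depending on $(\sigma X,\sigma^2\Xi)$, so $\partial_w^3\ell\in\sigma\cT$. The term with three fast derivatives therefore has size $N\hbar^3\sigma^2\leq1/N$. The others have size at most $\hbar^2\sigma+\hbar\sigma/N+N^{-2}$.

Composition with a function of $s$ alone has an expansion in powers of $1/N$. So all remainders are negligible away from the slow support of $a$.

\begin{prop}\label{p:W}
We have $\cW\subset\cC$. If $\varphi$ is smooth and $\varphi|_\cW$ has a local minimum at $s_0$, then $\cY\varphi(s_0)=0$.
\end{prop}

\textit{Proof.} Suppose that one of the assertions fails at $s_0\in\cW$; for the first one take $\varphi=0$. After adding $|s-s_0|^2$ and a constant, the minimum is strict and equal to $0$. Lemma \ref{l:pos}, applied to $\varphi$ or to $-\varphi$, provides $g$ such that \eqref{e:pos} holds with $|\langle\hat r_{s_0}f,f\rangle|$ in place of $\langle\hat r_{s_0}f,f\rangle$. Put $\Phi=\varphi+\sigma g$.

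Let $\mathcal B$ be the closed ball of radius $\delta_1$ about $s_0$. Near $\mathcal B$, the seminorms in (i) of $\ell-\ell_{s_0}$ and of $\bD\Phi-r_{s_0}$ are $O(\delta_1)+o(1)$. So, for $\delta_1$ small,
\begin{equation}\label{e:pos2}
\tfrac{c_0}2\|f\|_\cH^2\leq|\langle\Op(\bD\Phi)f,f\rangle|+2K\|\Op(\ell)f\|_{\cH^*}^2+O(N^{-\infty})
\end{equation}
whenever $f=\Op(a_1)U_\lambda$ and $a_1$ is almost slow with slow support in $\mathcal B$.

Take $\chi(s)\geq0$, supported in $\mathcal B$ and equal to $1$ on an open neighbourhood $\mathcal B'$ of $s_0$. Choose $0<\delta_0<\delta_1$ such that $\varphi>2\delta_0$ on $\cW\cap(\mathcal B\setminus\mathcal B')$. We show that if $U_\lambda$ has order $\nu$ on $\mathcal B\cap\{\varphi<\delta_0\}$, then it has order $\nu+\frac12$ there. This gives $s_0\notin\cW$, a contradiction.

For $0<\delta<\delta_0$, define almost slow symbols, vanishing for $\Phi\geq\delta$, by
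\[
a_1=\frac{\chi}{\delta-\Phi}\exp\Bigl(-\frac1{2(\delta-\Phi)}\Bigr),\qquad a=(\delta-\Phi)^2a_1^2 ,
\]
and let $f=\Op(a_1)U_\lambda$. Then $\bD a=-a_1^2\,\bD\Phi$, up to a symbol whose slow support avoids $\cW$. The operator $\Op(\ell)$ is symmetric, and $N\Op(\ell)U_\lambda=RU_\lambda$ up to a term which is negligible on $\mathcal O$. So (ii) and (iii) give
\begin{align*}
|\langle\Op(\bD\Phi)f,f\rangle|&\leq2|\langle RU_\lambda,\Op(a)U_\lambda\rangle|+O(N^{-2\nu-1})\\
&\leq(C\delta_1^2+o(1))\|f\|_\cH^2+O(N^{-2\nu-1}).
\end{align*}
In the last step we used that $\delta-\Phi=O(\delta_1)$ on $\mathcal B$; the constant $C$ is independent of $\delta_1$. By (ii) and the equation, we also have $\|\Op(\ell)f\|_{\cH^*}=O(N^{-\nu-1})$. For $\delta_1$ small, \eqref{e:pos2} now yields $\|f\|_\cH=O(N^{-\nu-1/2})$.

If $\chi_1(s)$ is supported in $\mathcal B'\cap\{\varphi<\delta\}$, then $\Op(\chi_1)=\Op(\chi_1/a_1)\Op(a_1)$ modulo $N^{-1}\Op(S(1))$, with a scalar remainder. So the order is $\nu+\frac12$ on this set. The other points of $\mathcal B\cap\{\varphi<\delta\}$ are not in $\cW$. Since $\delta<\delta_0$ is arbitrary, the proof is complete. \qed

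We now use Nagumo's theorem in its proximal form \cite[Section 4.2]{CLSW}. Let $\cY$ be a continuous vector field on a closed subset $\cW$ of an open set $\mathcal O\subset\R^n$. Suppose that $\cY\varphi=0$ at every local minimum of $\varphi|_\cW$, for every smooth $\varphi$. Then each point of $\cW$ lies on an integral curve of $\cY$ contained in $\cW$, which can be continued in both directions as long as it stays in a compact subset of $\mathcal O$.

Along our $\cY$, the variables $\tau,z,\zeta$ are constant, $|\dot y|\leq1$ and $|\dot\eta|\leq C(\tau+|\eta|)$. In view of \eqref{e:proj}, \emph{each point of $\cW$ yields an arc of a ray contained in $WF(u)$, which lasts as long as $(t,y)$ stays in the box}.

\subsection{Proof of Point 1 of Theorem \ref{t:main}}

Let $(t_0,\rho)\in WF(u)$. If $\rho\notin\Sigma$, the wave operator is of real principal type there, and the bicharacteristic through $(t_0,\rho)$ lies in $WF(u)$ by \cite{DH}.

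\smallskip

Let $\rho\in\Sigma\setminus\Sigma_2$. This case is covered by \cite{Mel,Let} for compact $M$; here is a direct argument. If some point of $\R\times\{\rho\}$ is a limit of points of $WF(u)$ outside $\R\times\Sigma$, Lemma \ref{l:limit} gives $\R\times\{\rho\}\subset WF(u)$. Otherwise $WF(u)\subset\R\times\Sigma$ near this line. Let $\varphi(t,q,p)$ have a local minimum on $WF(u)$ at a point there. Adding a combination of $h_1$ and $h_2$ does not change $\varphi$ on $WF(u)$. Since $h_{12}\neq0$, we may thus assume that $\bD\varphi=\partial_t\varphi\cdot\mathrm{Id}$ at that point. The proof of Proposition \ref{p:W} now applies in the ordinary semiclassical calculus, with $N=\lambda$, no fast variable, $\cH=L^2$ and $K=0$. It gives $\partial_t\varphi=0$, and Nagumo's theorem concludes.

\smallskip

Finally, let $\rho\in\Sigma_2$. If $(t_0,\rho)$ is a limit of points of $WF(u)$ outside $\R\times\Sigma_2$, we use the previous cases and Lemma \ref{l:limit}. Otherwise $\tau=\eta=0$ on $WF(U)$ near $(t_0,\rho)$. Take $\Gamma$ and the box long and centred at this point.

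Consider a cutoff at frequency $\lambda$ to a small neighbourhood of the point. Applied to $U$, it has norm at least $\lambda^{-C}$ along a sequence $\lambda\to\infty$. Decompose it into a piece $|(\tau,\eta)|\lesssim\lambda^{1/3}$ and $O(\log\lambda)$ dyadic pieces $|(\tau,\eta)|\sim N\geq\lambda^{1/3}$. For each $\lambda$, one piece has norm at least $\lambda^{-C-1}$. For these pieces $N=o(\lambda)$, because $\tau=\eta=0$ on $WF(U)$.

After extraction, either $N\lambda^{-1/3}$ is bounded, and we use the quantum regime, or it tends to infinity, and we use the classical one. In both cases, by compactness, $\cW$ contains a point whose projection is in the closure of the chosen neighbourhood. So $WF(u)$ contains arbitrarily long arcs of rays passing arbitrarily close to $(t_0,\rho)$. Lemma \ref{l:limit} concludes, since $WF(u)$ is closed. \qed

\section{Solutions with a prescribed wave-front}\label{s:suf}
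\subsection{Superposition of wave packets}

We say that a ray $\gamma$ \emph{carries packets} if, on each compact time interval, there are solutions $u_\lambda$, $\lambda\to\infty$, with the following properties. First, $u_\lambda(0)\in C_0^\infty$ and $\|u_\lambda(0)\|=1$. Second, $u_\lambda(t)$ is semiclassically microlocalized at the point $\gamma(t)$, with parameter $1/\lambda$. This is understood uniformly in $t$, with errors $O(\lambda^{-\infty})$ in $L^2(M)$ and in $C^\infty_{\rm loc}$. A ray is \emph{realizable} on $J$ if it is a locally uniform limit on $J$ of rays carrying packets.

\begin{lemm}\label{l:sum}
If $W$ is closed, conic, and a union of realizable rays, then \eqref{e:real} holds for some $u$ with $u(0)\in L^2$.
\end{lemm}

\textit{Proof.} Exhaust $J$ by compact intervals $J_n$. Among the given rays, choose a sequence whose tails are all dense. Let $\gamma_n$ carry packets and be $1/n$-close on $J_n$ to the $n$-th term. Fix a countable family $B_j$ of operators of order $0$ with compactly supported kernels, such that each point of $S^*M$ has a neighbourhood on which some $B_j$, with arbitrarily small microsupport, is the identity. Let $\chi_j\in C_0^\infty$ satisfy $\chi_jB_j=B_j$.

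By taking $\lambda$ large, we choose successively packets $u_n$ along $\gamma_n$ such that, for $j,l\leq n$ and $t\in J_n$:
\begin{itemize}
\item $\|\partial_t^lB_ju_n(t)\|_{H^n}\leq4^{-n}$ if $\gamma_n(t)$ is at distance at least $1/n$ from the microsupport of $B_j$;
\item $\|(1-B_j^*)u_n(t)\|\leq4^{-n}$ if $B_j$ is the identity on the $1/n$-neighbourhood of $\gamma_n(t)$;
\item $\|\chi_ju_n(t)\|_{H^{-1}}\leq4^{-n}$, and $|\langle u_n(0),u_l(0)\rangle|\leq8^{-n}$ for $l<n$.
\end{itemize}
Let $u=\sum2^{-n}u_n$. By the first condition, the wave-front sets in \eqref{e:real} are contained in the stated sets.

Conversely, let $(t,\rho)\in W$. Then $\gamma_n(t)\to\rho$ along a subsequence. Suppose $\rho\notin WF(u(t))$. Some $B_j$ is then the identity near $\rho$ and satisfies $B_ju(t)\in C_0^\infty$. Along the subsequence,
\[
\langle u(t),u_n(t)\rangle=\langle B_ju(t),u_n(t)\rangle+\langle u(t),(1-B_j^*)u_n(t)\rangle=O(4^{-n}).
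\]
But by unitarity the left-hand side is $2^{-n}+O(8^{-n})$. \qed

\subsection{Quantum rays}

\begin{prop}\label{p:packets}
Quantum rays and bicharacteristics carry packets.
\end{prop}

\textit{Proof.} In the coordinates of Lemma \ref{l:nf}, put $\eta=b^{1/3}\mu$. A quantum ray is then a trajectory $(y(t),\eta(t))$ of the Hamiltonian $b(y)^{1/3}F_k(\eta\,b(y)^{-1/3})$, with some energy $\tau_0>0$. Let $\epsilon=\lambda^{-1/3}$ and $\dot\alpha=\eta\dot y-\tau_0$. We look for
\[
V\sim e^{i(\alpha(t)+\eta(t)(y-y(t)))/\epsilon+i\lambda z\cdot\zeta_0}\sum_{j\geq0}\epsilon^{j/2}a_j(t,X,Y,Y'),
\]
where $X=x/\epsilon$, $Y=(y-y(t))/\sqrt\epsilon$, $Y'=\sqrt\lambda\,z$, and the $a_j$ are Schwartz functions. On the amplitude, $i\epsilon\partial_t$ acts as
\begin{equation}\label{e:dt}
\tau_0+\sqrt\epsilon\,T_1+i\epsilon\partial_t,\qquad T_1=\dot yD_Y-\dot\eta Y .
\end{equation}
After conjugation, $-\Delta$ is microlocally $A_1'A_1+A_2'A_2$, where $A_j$ and $A_j'$ are classical operators with principal symbol $h_j$. By Taylor's formula they act on amplitudes as asymptotic series in $\sqrt\epsilon$ of differential operators with polynomial coefficients. The series for $\epsilon A_1$ and $\epsilon A_2$ are
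\[
D_X+O(\epsilon),\qquad \eta(t)+\sqrt\epsilon D_Y+X^2b(y(t)+\sqrt\epsilon Y)+O(\epsilon),
\]
and likewise for $\epsilon A_j'$. In the terms $O(\epsilon)$, the coefficient of $\epsilon$ acts in $X$ only. Let $H=D_X^2+(\eta+b(y)X^2)^2$, evaluated on the trajectory. Then $\epsilon^2(\partial_t^2-\Delta)$ acts as $\sum\epsilon^{j/2}L_j$, where
\[
L_0=H-\tau_0^2,\qquad L_1=Y\partial_yH+D_Y\partial_\eta H-2\tau_0T_1,\qquad L_2=-2i\tau_0\partial_t+L_2'.
\]
Here $L_2'$ is the sum of a symmetric operator which is quadratic in $(Y,D_Y)$ and of an operator in $X$ alone.

Let $\Pi$ be the orthogonal projection in $X$ on $\ker L_0=\mathbb C\psi_t$. The Feynman--Hellmann formula and Hamilton's equations give $\Pi L_1\Pi=0$. Write $a_j=f_j(t,Y,Y')\psi_t+a_j^\perp$. The $(1-\Pi)$-part of the equation of order $j$ determines $a_j^\perp$ from $a_0,\dots,a_{j-1}$, because the reduced resolvent of $H$ preserves the Schwartz space. The $\Pi$-part of the equation of order $j+2$ reads
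\[
\Pi(L_2-L_1L_0^{-1}L_1)(f_j\psi_t)=\text{terms determined by }f_0,\dots,f_{j-1}.
\]
This is a Schr\"odinger equation in $Y$ with a real quadratic Hamiltonian, plus a scalar function of $t$. It is solvable in the Schwartz space for all times. We take $f_0\neq0$, sum by Borel's lemma, return to $M$, cut off and normalize.

We obtain $V$, microlocalized at $\gamma(t)$, with $(\partial_t^2-\Delta)V=O(\epsilon^\infty)$ in $C_0^\infty$. Let $V_1=(i\partial_t-\sqrt{-\Delta})V$. Then $(i\partial_t+\sqrt{-\Delta})V_1=O(\epsilon^\infty)$. So, for each $n$,
\[
\tau_0^n\|V_1\|\leq\|(\epsilon\sqrt{-\Delta}+\tau_0)^nV_1\|=\|(i\epsilon\partial_t-\tau_0)^nV_1\|+O(\epsilon^\infty)=O(\epsilon^{n/2-C}),
\]
by \eqref{e:dt}, with $C$ independent of $n$. By Duhamel's formula, $V$ differs from the solution with datum $V(0)$ by $O(\epsilon^\infty)$ in $L^2$. By interpolation this holds in the domain of every power of $\Delta$, and by subellipticity in $C^\infty_{\rm loc}$.

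Along a bicharacteristic, we take for $V$ a Gaussian beam of infinite order for the wave operator \cite{Ral}, with $\epsilon=1/\lambda$. The last paragraph applies unchanged. \qed

Constant rays in $\Sigma\setminus\Sigma_2$ are limits of bicharacteristics, by Lemma \ref{l:limit}. They are dense among constant rays. So all constant rays are realizable.

\subsection{Classical rays}

We describe a classical ray by $(y(t),m(t))$, where $y$ is the parameter along the orbit of $Z$, and we write $b=b(y)$.

\begin{prop}\label{p:adiab}
Adiabatic rays are realizable.
\end{prop}

\textit{Proof.} An adiabatic ray is determined by $(y(0),m(0))$. Indeed \eqref{e:c} is smooth for $m\neq-1$. Near $m=-1$ we have $m=S^{-1}(I\sqrt{b(y)})$, so that $\dot y$ is a continuous non-vanishing function of $y$.

Take quantum rays starting at $y(0)$, with $k_n\to\infty$ and $\mu_n/F_{k_n}(\mu_n)\to m(0)$ at $t=0$. By the proof of Lemma \ref{l:limit}, a subsequence converges to a classical ray with the given initial data. If $m(0)=1$, we are done by uniqueness. Otherwise $m<1$ on the limit, and Weyl's law gives $\pi k_n\sim F_{k_n}(\mu_n(t))^{3/2}S(m(t))$ for each $t$. Since $b^{1/3}F_{k_n}$ is conserved, the limit is adiabatic. \qed

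To realize sliding, we use bicharacteristics with $|h|=\sigma^2\to0$ which start with $(z,\zeta)=(0,\zeta_0)$. Put
\[
X=x/\sigma,\qquad m=\eta/\sigma^2,\qquad (h_1,h_2)=\sigma^2(\sin\theta,\cos\theta).
\]
By the proof of Lemma \ref{l:limit}, all limits of $(y,m)$ are classical rays. We work on an interval $[0,T]$, with $m$ in a compact subset of $(-\infty,1)$. Lemma \ref{l:nf} gives
\begin{equation}\label{e:pend}
\begin{gathered}
\sigma\dot X=\sin\theta+O(\sigma^2),\qquad\sigma\dot\theta=-2bX+O(\sigma),\qquad\dot m=-b'X^2\cos\theta+O(\sigma),\\
\cos\theta=m+\beta X^2+c\sin\theta,\qquad c=O(\sigma^2).
\end{gathered}
\end{equation}

A \emph{swing} is a time at which $\theta\in2\pi\mathbb Z$. At a swing $|X|$ is bounded below. So swings depend continuously on the bicharacteristic, and the sign of $X$ at a swing is locally constant. The swings divide $[0,T]$ into \emph{gaps}. A gap between two swings is a \emph{rotation} if the two signs agree, and a \emph{libration} otherwise. Its length is at least $\sigma/C$. Comparison with the pendulum gives:
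\begin{enumerate}
\item[($*$)] If $m$ stays away from $-1$, a gap between two swings has length $\sigma\bigl(P(m)/(2\sqrt b)+o(1)\bigr)$. It is a rotation if $m<-1$ and a libration if $m>-1$.
\end{enumerate}
Thus an excursion takes $(\Theta+o(1))/\sigma$ swings. We call a gap \emph{long} if its length is at least $\sqrt\sigma$. On a long gap $m=-1+o(1)$.

\begin{lemm}\label{l:gap}
Consider a time interval on which $|m+1|$ is small and $|b'|$ is bounded below. For small $\sigma$, the following holds on this interval.
\begin{enumerate}
\item No gap following a long gap is long. These gaps are librations if $b'<0$, and rotations if $b'>0$.
\item If no gap is longer than $\sqrt\sigma$, then no limit ray has $m=-1$ on a subinterval.
\end{enumerate}
\end{lemm}

\textit{Proof.} Let $e=m+1-\sigma\frac{b'}{2b}X\sin\theta$. By \eqref{e:pend},
\[
\dot e=-\frac{b'}{2b}\sin^2\theta+O(\sigma).
\]
Let $\pm$ be the sign of $-b'$. Over a time $\sqrt\sigma$, the function $\pm e$ is increasing up to an error $O(\sigma^{3/2})$. It gains at least $\sigma/C$ within a time $O(\sigma)$ on each side of each swing.

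At distance at least $C\sigma$ from the ends of a gap, $(X,\theta)$ is in a small neighbourhood of the saddle $(0,\pi)$. Indeed, from any other position a swing occurs within a time $O(\sigma)$, forwards or backwards. Near the saddle, the linear part of \eqref{e:pend} has eigenvalues $\pm\sqrt{2b}/\sigma$. We estimate the stable coordinate forwards and the unstable one backwards. At distance $D$ from the ends of the gap, this gives $|X|+|\theta-\pi|\leq C(\exp(-D/C\sigma)+\sigma)$. Therefore
\begin{equation}\label{e:hyp}
|e|\leq C\bigl(\exp(-D/C\sigma)+\sigma^2\bigr).
\end{equation}

1. At a time $\sqrt\sigma/2$ before the end of the long gap, $e=O(\sigma^2)$. Hence $\pm e\geq\sigma/C$ at the end of this gap, and for a time $\sqrt\sigma$ afterwards. By \eqref{e:hyp} the next gap is not long, and we can iterate. A rotation contains a time at which $\theta=\pi$ modulo $2\pi$, where $e=-\beta X^2\leq0$. A libration contains a time at which $X=0$, where $e\geq-C\sigma^2$. This determines the type.

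2. The values of $\pm e$ at the swings increase by steps of at least $\sigma/C$. Count the gaps from the place where $|e|$ is smallest. With boundedly many exceptions, $|e|\geq n\sigma/C$ on the $n$-th one. By \eqref{e:hyp}, its length is at most $C\sigma\log(C/n\sigma)$. Summing over $n$, the time spent in $\{|e|\leq\delta\}$ is $O(\delta|\log\delta|+\sqrt\sigma)$. \qed

\begin{prop}\label{p:slide}
If there is no isochronous excursion of duration less than $|J|$, then every classical ray is realizable on $J$.
\end{prop}

\textit{Proof.} We may assume that $[0,T]\subset J$ and that the ray meets $m=-1$ on $[0,T]$. It suffices to approximate it on $[0,T]$ by bicharacteristics.

\smallskip

\textit{Step 1: reduction to finitely many excursions.} Work on a slightly larger interval. Only finitely many components of $\{m\neq-1\}$ reach $|m+1|>\delta$. On each of them, change the action slightly, downwards if $m>-1$ and upwards if $m<-1$. By Sard's theorem we can make $S(-1)/I$ a regular value of $\sqrt b$. The new arc is close to the old one. Since $S(m)=I\sqrt b$, it meets $m=-1$ a little after the old starting point and a little before the old end point, at points where $b'\neq0$.

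Between two of these components $y$ was decreasing, so we can join the new arcs by slides of positive length. On the discarded parts the speed was $-1+o(1)$ as $\delta\to0$. So the resulting rays converge to the given one. We may therefore assume that the ray is a finite alternation of slides and excursions, the first and last pieces being possibly incomplete.

\smallskip

We now follow the ray with a continuous path of bicharacteristics, which we shrink at each stage. The errors tend to $0$ when $\sigma\to0$ and then an auxiliary parameter $\delta$ tends to $0$.

\smallskip

\textit{Step 2: from an excursion to the next slide.} Suppose that an excursion starts at $y_0$ and ends at time $t_1<T$. It is not isochronous, so there are two starting points within $\delta$ of $y_0$ with phases $\Theta_0<\Theta_1$. Assume that we have a path of bicharacteristics, indexed by $\alpha\in[0,1]$, in which a long gap ends at a swing, labelled $0$. Assume that the position of this swing runs between these two points as $\alpha$ goes from $0$ to $1$. By Lemma \ref{l:gap}, every limit leaves $m=-1$ at once and follows an excursion of the family.

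Denote the subsequent swings by $T_i(\alpha)$, with $T_i=T$ if there is no $i$-th swing before $T$. These are continuous functions. Gap number $i$ is $[T_i,T_{i+1}]$. Fix $\Theta_0<\bar\Theta<\Theta_1$ and let $j=\lfloor\bar\Theta/\sigma\rfloor$. For $\alpha=1$, gap $j$ is in the interior of the excursion. By Lemma \ref{l:gap} and ($*$), the gaps $0,\dots,j$ are then not long, and they all have the same type. Call it the \emph{old} type.

Let $A$ be the component containing $1$ of the closed set on which the gaps $0,\dots,j-1$ have length at most $\sqrt\sigma$. By continuity of the signs, these gaps have the old type throughout $A$. For $\alpha\in A$, the time $T_j$ cannot exceed the end of the excursion by more than $o(1)$. Otherwise, by Point 2 of Lemma \ref{l:gap}, a limit would cross $m=-1$, and the type would change by ($*$). Since $\Theta_0<\bar\Theta$, it follows that $0\notin A$.

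Thus $A=[\alpha',1]$ with $\alpha'>0$, and for $\alpha'$ some gap $i<j$ has length exactly $\sqrt\sigma$. By ($*$) and Point 1 of Lemma \ref{l:gap}, this gap lies near the end of the excursion. By Point 1 again, gap $j$ is not long for $\alpha'$, and it does not have the old type.

The swing $j+1$ therefore has opposite signs at the two ends of $A$. It cannot occur before $T$ for all $\alpha\in A$. So on $A$ the function $T_{j+1}$ takes every value from $t_1+o(1)$ to $T$. When gap $j$ is long it begins at $t_1+o(1)$, and on it the limits slide at speed $-1$.

If the next slide of the ray lasts until $T$, we choose $\alpha$ with $T_{j+1}=T$. If it ends at $t_2<T$, we first restrict to a subpath on which $T_{j+1}$ runs through $[(t_1+t_2)/2,T]$. The position $y(T_{j+1})$ then covers a fixed neighbourhood of $y(t_2)$. A further restriction gives the path needed for the next excursion. If that excursion is incomplete, any member with $y(T_{j+1})=y(t_2)$ will do.

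\smallskip

\textit{Step 3: the beginning.} If $m(0)\neq-1$, take bicharacteristics which swing at $t=0$, with slow variables $(y(t'),m(t'))$, $0\leq t'\leq\delta$. The phase remaining before the end of the excursion decreases strictly with $t'$, so the argument of Step 2 applies.

If the ray starts by sliding, take $y=y(0)$, $\theta=\pi$ and $X\in[-\delta,\delta]$ at $t=0$. At the two ends of this path, the first swing occurs at a time $o(1)$, with opposite signs. Its time therefore takes every value up to $T$, and we continue as at the end of Step 2. \qed

Theorem \ref{t:smooth} follows from Lemma \ref{l:sum} and Propositions \ref{p:packets}, \ref{p:adiab} and \ref{p:slide}.

\section{The function $\Theta$}\label{s:theta}

Point 2 of Theorem \ref{t:main} follows from Theorem \ref{t:smooth} and the next result.

\begin{prop}
An isochronous excursion lasts at least $(1+m_*)/\sup|\kappa|$. If $b$ is analytic along the orbits of $Z$, there is no isochronous excursion.
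\end{prop}

\textit{Proof.} Put $f=\sqrt{b(y)}$, so that $S(m)=If(y)$ on an excursion. Where $m<m_*$ we have
\begin{equation}\label{e:dTheta}
d\Theta=2f\,|dy|/|Q(m)| .
\end{equation}
Suppose first that the excursion does not reach $m_*$, and increase $I$. Then $m$ increases at each fixed $y$. If $m>-1$, the range of $y$ grows and $|Q|$ decreases. If $m<-1$, the range shrinks and $|Q|$ increases. In both cases $\Theta$ is strictly monotonic. An isochronous excursion must therefore go from $-1$ to $m_*$ and back. As $|\dot m|\leq2|\kappa|$ for $|m|\leq1$, the first assertion follows.

\smallskip

Now let $f$ be analytic, and consider an excursion which reaches $m_*$. It starts at a point $y_1$ and moves to the left, up to the first point $y_-$ where $If=S(m_*)$. It then moves to the right, up to the next such point $y_+$. Finally it moves to the left, up to the first point $y_2$ where $If=S(-1)$. We have $f'\neq0$ at these four points, because a point with $m=m_*$ and $f'=0$ is an equilibrium of \eqref{e:c}.

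The function $\Theta(I)$ is analytic. Indeed, \eqref{e:c} is analytic away from the ends. Near an end, \eqref{e:PQS} gives $d\Theta=-f\,dm/(If')$ with $y=f^{-1}(S(m)/I)$, and this is analytic in $I$ uniformly in $m$.

Increase $I$, and let $[I_0,I_c)$ be the maximal interval on which the family continues. It suffices to show that $\Theta$ is not constant on it. The four points move monotonically inwards, so they have limits $y_\pm^c$ and $y_i^c$, and $I_c<\infty$.

Suppose that $I_cf=S(m_*)$ and $f'=0$ at some point of $[y_-^c,y_+^c]$. Then the excursions approach an equilibrium. The time spent near it tends to infinity, and so does $\Theta$.

Otherwise, by maximality, $f'(y_i^c)=0$ for $i=1$ or $i=2$. Cut the excursions at two fixed positions near their ends. The middle part of $\Theta$ is smooth up to $I_c$. The two end parts are increasing in $I$, by \eqref{e:dTheta}. Let $D=|y_i(I)-y_i^c|$, so that $I_c-I=O(D^2)$. Since $f-f(y_i^c)$ vanishes to finite order, we have $|Q(m)|\leq C|\log|y-y_i^c||$ near $y_i^c$ on the limiting arc. So between $I$ and $I_c$, the $i$-th end part increases by at least $D/(C|\log D|)$. This is not $O(I_c-I)$, and $\Theta$ is not constant. \qed

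\end{document}
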